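# The strong tree property and the singular cardinal hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the strong tree property at a regular cardinal κ implies the singular cardinal hypothesis at every singular μ > κ that is not a fixed point of the aleph function. In particular, the strong tree property at ℵ₂ implies SCH at $\aleph_\omega$. The restriction on μ can be dropped if κ is weakly inaccessible or satisfies simultaneous stationary reflection. Consequently, if $\aleph_\omega$ is a strong limit or there is a weakly inaccessible cardinal, the strong tree property cannot hold at all regular cardinals above ℵ₁.

## 1. Introduction

Throughout, κ is a regular uncountable cardinal and $P_\kappa X=\{x\subseteq X:|x|<\kappa\}$. The *trace* of a set $F$ on $x$ is $F\cap x$.

A *$(\kappa,X)$-tree* is a sequence $\langle T_x:x\in P_\kappa X\rangle$ of nonempty sets $T_x\subseteq P(x)$ such that $t\cap x\in T_x$ whenever $x\subseteq y$ and $t\in T_y$. It is *thin* if $|T_x|<\kappa$ for all $x$. A *cofinal branch* is a set $b\subseteq X$ with $b\cap x\in T_x$ for all $x$.

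The principle $\mathrm{TP}(\kappa,\lambda)$ says that every thin $(\kappa,X)$-tree with $|X|\le\lambda$ has a cofinal branch. The *strong tree property* $\mathrm{TP}_\kappa$ says that this holds for all λ. It follows from the super tree property $\mathrm{ITP}_\kappa$. For inaccessible κ, these two principles characterize strong compactness (Jech) and supercompactness (Magidor). Both can hold at ℵ₂ [17].

We say that *SCH holds at* a singular μ if either μ is not a strong limit or $2^\mu=\mu^+$. Solovay [13] proved that SCH holds above a strongly compact cardinal. This suggests two questions, raised in [3, 5] and stated in this form in [7].

**Question 1.** Does $\mathrm{TP}_\kappa$, or even $\mathrm{ITP}_\kappa$, imply SCH above κ?

**Question 2.** Can $\mathrm{TP}_\kappa$, or even $\mathrm{ITP}_\kappa$, hold for all regular $\kappa\ge\aleph_2$?

### Previous results

Viale [15] derived SCH from PFA. Work of Viale [16] and Krueger [6] derives SCH above κ from the ineffable *slender* tree property at κ. Lambie-Hanson and Stejskalová [8] weakened that hypothesis and obtained Shelah's Strong Hypothesis, $\mathrm{pp}(\mu)=\mu^+$, above κ. Lambie-Hanson [7] obtained the same conclusion from a narrow system property.

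All these arguments need branches through trees that need not be thin. Adkisson [2] identifies this obstacle and lists Question 1 as open for both principles in October 2026. To my knowledge, no instance of SCH was known to follow from $\mathrm{TP}_\kappa$ or $\mathrm{ITP}_\kappa$ alone when κ is not inaccessible.

### New results

**Theorem A.** *Let μ > κ be singular with $\mu<\aleph_\mu$. If $\mathrm{TP}(\kappa,\mu)$ holds, then $\mathrm{pp}(\mu)=\mu^+$ and SCH holds at μ.*

The second theorem uses two notions studied by Sharon and Viale [9].

* $R(\kappa,\chi)$ says that there is a stationary $S\subseteq\kappa$ such that any family of at most χ stationary subsets of $S$ reflects simultaneously at some $\varepsilon<\kappa$ of uncountable cofinality.
* For singular ν > κ, the set $S^{\nu^+}_\kappa=\{\delta<\nu^+:\operatorname{cf}\delta=\kappa\}$ is *weakly approachable* if there are sets $a_\alpha\in[\nu^+]^{<\nu}$, for $\alpha<\nu^+$, and a club $E\subseteq\nu^+$ with the following property. Every $\delta\in E\cap S^{\nu^+}_\kappa$ has a cofinal subset of order type κ, each proper initial segment of which is contained in some $a_\alpha$ with $\alpha<\delta$.

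**Theorem B.** *Assume $\mathrm{TP}_\kappa$ and one of the following:*

* (a) *κ is weakly inaccessible;*
* (b) *$R(\kappa,\chi)$ holds for every χ < κ;*
* (c) *$S^{\nu^+}_\kappa$ is weakly approachable for every cardinal ν > κ of cofinality less than κ.*

*Then $\operatorname{cf}(P_\kappa\lambda,\subseteq)=\lambda$ for every regular λ ≥ κ. Moreover, $\mathrm{pp}(\mu)=\mu^+$ and SCH holds at μ for every singular μ > κ.*

By Specker's theorem [14], $2^\mu=\mu^+$ yields a special $\mu^{++}$-Aronszajn tree. This gives the following.

**Corollary C.** *Assume $\mathrm{TP}_\kappa$, and let μ > κ be a singular strong limit. If $\mu<\aleph_\mu$, or if one of (a)–(c) holds, then the tree property fails at $\mu^{++}$.*

*Hence the strong tree property fails at some regular cardinal above ℵ₁ if there is a singular strong limit $\mu<\aleph_\mu$, or if there is a weakly inaccessible cardinal.*

For comparison, the ordinary tree property can hold at all regular cardinals from ℵ₂ through $\aleph_{\omega^2+3}$, with $\aleph_{\omega^2}$ a strong limit [4]. By Corollary C, no uncountable cardinal below $\aleph_{\omega^2}$ has the strong tree property in any such model.

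Thus Question 1 is settled for all weakly inaccessible κ, and for every κ at all non-fixed points μ. I do not settle the remaining case, in which μ is a fixed point and κ is a successor cardinal for which both (b) and (c) fail. Question 2 remains open only for models with no weakly inaccessible cardinal in which every singular strong limit is a fixed point.

### Method

Sharon and Viale [9] close the entries of a covering matrix under limits and under earlier entries. They then study the matrix below a point of cofinality κ, using reflection at κ. We use this idea for a different purpose: sufficiently closed sets have few traces on small sets, so they generate thin trees.

For Theorem B we carry this out on covering matrices. For Theorem A, a pcf argument reduces the problem to successors of regular cardinals, where no reflection is needed.

## 2. Quoted results

We use the following theorems of Shelah [11]; see also [1]. Here $A$ is a nonempty set of uncountable regular cardinals with $|A|<\min A$, and $J_{<\lambda}[A]=\{a\subseteq A:\operatorname{pcf}(a)\subseteq\lambda\}$. A *scale* is a sequence that is increasing and cofinal modulo bounded sets.

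* **(P1)** We have $\operatorname{cf}(\prod A)=\max\operatorname{pcf}(A)$. For every cardinal λ, any subset of $\prod A$ of size less than λ is bounded modulo $J_{<\lambda}[A]$. There is also a set $B\subseteq A$ such that all members of $\operatorname{pcf}(B)$ are at most λ and $\lambda\notin\operatorname{pcf}(A\setminus B)$.
* **(P2)** If $C\subseteq\operatorname{pcf}(A)$ is countable, then $\operatorname{pcf}(C)\subseteq\operatorname{pcf}(A)$.
* **(P3)** Every singular ν is the supremum of an increasing $\operatorname{cf}(\nu)$-sequence of regular cardinals whose product carries a scale of length $\nu^+$. If $\operatorname{cf}\nu>\omega$, the sequence can be taken to be $\langle\mu_i^+\rangle$, with $\langle\mu_i\rangle$ increasing and continuous.
* **(P4)** If μ is singular, χ < μ is infinite, and the set $A$ of regular cardinals in $(\chi,\mu)$ has size at most χ, then $\operatorname{cf}([\mu]^\chi,\subseteq)=\max\operatorname{pcf}(A)$.
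* **(P5)** If μ is singular of uncountable cofinality and $\mathrm{pp}(\nu)=\nu^+$ for stationarily many ν < μ, then $\mathrm{pp}(\mu)=\mu^+$.
* **(P6)** For every infinite χ there is a family of $\chi^{+3}$ subsets of $\chi^{+3}$, each of order type $\chi^+$, such that every club of $\chi^{+3}$ contains one of them.

Recall that $\mathrm{pp}(\mu)$ is the supremum of the cofinalities $\operatorname{cf}(\prod a/U)$, where $a$ is a cofinal set of $\operatorname{cf}\mu$ regular cardinals below μ and $U$ is an ultrafilter on $a$ containing no bounded set. Each such cofinality is at least $\mu^+$.

We also use Silver's theorem [12]: if μ is singular of uncountable cofinality and $2^\nu=\nu^+$ for stationarily many ν < μ, then $2^\mu=\mu^+$.

## 3. Proof of Theorem A

"Almost all $n$" means all but finitely many $n<\omega$. Let μ be singular of cofinality ω. A *reversal at μ* is an increasing sequence $\langle\lambda_n:n<\omega\rangle$ of regular cardinals, cofinal in μ, such that:

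* any $\mu^+$ functions in $\prod_n\lambda_n$ have a common bound modulo finite sets;
* $\prod_n\lambda_n^+$ carries a scale of length $\mu^+$.

We show that a counterexample to Theorem A of countable cofinality gives a reversal, and that a reversal gives a thin tree with no cofinal branch.

**Lemma 3.1.** *Suppose that $\operatorname{cf}\mu=\omega<\mu<\aleph_\mu$ and there is no reversal at μ. Then, for all sufficiently large χ < μ, the set of regular cardinals in $(\chi,\mu)$ has $\max\operatorname{pcf}$ equal to $\mu^+$.*

*Proof.* Write $\mu=\aleph_\delta$, so that δ < μ. Let $A$ be the set of regular cardinals in $(|\delta|,\mu)$. Then $|A|\le|\delta|<\min A$. No member of $A$ is a fixed point of the aleph function, so every member of $A$ is a successor cardinal.

Take $B\subseteq A$ as in (P1) for $\lambda=\mu^+$. Since $\mu^+\notin\operatorname{pcf}(A\setminus B)$, (P3) shows that $B$ is unbounded in μ. It suffices to show that $A\setminus B$ is bounded. Suppose it is not.

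For $\lambda\in A\setminus B$, write the least member of $B$ above λ as $\nu(\lambda)^+$. Then $\lambda\le\nu(\lambda)$ and $B\cap[\lambda,\nu(\lambda)]=\emptyset$. Choose an increasing sequence $\langle\nu_n\rangle$ of such values $\nu(\lambda)$, cofinal in μ, whose terms are either all singular or all regular. The set $C=\{\nu_n^+:n<\omega\}$ is contained in $B$, so $\max\operatorname{pcf}(C)=\mu^+$.

Suppose the $\nu_n$ are singular. Then $A\setminus B$ contains a final segment of the regular cardinals below each $\nu_n$. By (P3), $C\subseteq\operatorname{pcf}(A\setminus B)$. By (P2), $\mu^+\in\operatorname{pcf}(A\setminus B)$, a contradiction.

So the $\nu_n$ are regular, and $a=\{\nu_n:n<\omega\}\subseteq A\setminus B$. Every nonprincipal ultraproduct of $a$ has cofinality greater than $\mu^+$. Hence $J_{<\mu^{++}}[a]$ is the ideal of finite sets, and (P1) gives the first property of a reversal.

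Likewise, $J_{<\mu^+}[C]$ is the ideal of finite sets. By (P1), $\prod C$ is $\mu^+$-directed modulo finite sets and has a cofinal subset of size $\mu^+$. It therefore carries a scale of length $\mu^+$. Thus $\langle\nu_n\rangle$ is a reversal, a contradiction. ∎

The next lemma is a variant of Shelah's construction of partial squares at successors of regular cardinals [10].

Fix a regular $\lambda>\omega_1$. For each $\gamma<\lambda^+$, fix a continuous ⊆-increasing sequence $\langle S_\eta(\gamma):\eta<\lambda\rangle$ of sets of size less than λ with union γ. Call $F\subseteq\lambda^+$ *η-coherent* if:

* $F$ contains the supremum of each of its nonempty countable subsets;
* $F\cap\gamma=S_\eta(\gamma)$ for every $\gamma\in F$.

The empty set is η-coherent.

**Lemma 3.2.**

1. *For each η < λ and $x\subseteq\lambda^+$, the η-coherent sets have at most $|x|+\aleph_0$ traces on $x$.*
2. *For each $\gamma<\lambda^+$ there is a club $E_\gamma\subseteq\lambda$ such that $S_\eta(\gamma)\cup\{\gamma\}$ is η-coherent for every $\eta\in E_\gamma$ of uncountable cofinality.*

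*Proof.* (1) Let $F$ be η-coherent with $F\cap x\ne\emptyset$, and put $\sigma=\sup(F\cap x)$. There are at most $|x|+\aleph_0$ possible values of σ. We show that each value gives at most two traces.

If $\sigma\in F$, then $F\cap x=(S_\eta(\sigma)\cup\{\sigma\})\cap x$.

If $\sigma\notin F$, then $\operatorname{cf}\sigma>\omega$, the set $F\cap\sigma$ is ω-closed and unbounded in σ, and $F\cap x\subseteq\sigma$. Two such sets $F,F'$ have unboundedly many common points γ < σ. At each of these, $F\cap\gamma=S_\eta(\gamma)=F'\cap\gamma$. So $F\cap x=F'\cap x$.

(2) Put $F_\eta=S_\eta(\gamma)\cup\{\gamma\}$. Since λ is regular, for each ζ < λ there is $h(\zeta)<\lambda$ such that $F_{h(\zeta)}$ contains the topological closure of $F_\zeta$ and, for all $\alpha\in F_\zeta$,
$$S_\zeta(\alpha)\subseteq F_{h(\zeta)}\qquad\text{and}\qquad F_\zeta\cap\alpha\subseteq S_{h(\zeta)}(\alpha).$$
Let $E_\gamma$ be the club of limit ordinals closed under $h$. For $\eta\in E_\gamma$, continuity gives $F_\eta\cap\alpha=S_\eta(\alpha)$ for all $\alpha\in F_\eta$. If also $\operatorname{cf}\eta>\omega$, every nonempty countable subset of $F_\eta$ lies in some $F_\zeta$ with ζ < η. Its supremum then lies in $F_\eta$. ∎

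**Proposition 3.3.** *If there is a reversal at μ, then $\mathrm{TP}(\kappa,\mu)$ fails for every regular uncountable κ < μ.*

*Proof.* Let $\langle\lambda_n\rangle$ be a reversal. We may assume $\lambda_0>\kappa$. Let $\langle f_\alpha:\alpha<\mu^+\rangle$ be a scale in $\prod_n\lambda_n^+$. Fix sets $S^n_\eta(\gamma)$ and clubs $E^n_\gamma$ as above for each $\lambda_n$.

**Step 1: one coherence parameter for the whole scale.** For $\alpha<\beta<\mu^+$ and $n<\omega$, choose a club $E^n_{\alpha\beta}\subseteq E^n_{f_\beta(n)}$ such that, if $f_\alpha(n)<f_\beta(n)$, then
$$f_\alpha(n)\in S^n_\eta(f_\beta(n))\quad\text{for all }\eta\in E^n_{\alpha\beta}.$$

There are only $\mu^+$ pairs α < β. By the first property of a reversal, we can build a pointwise strictly increasing sequence $\langle g_\zeta:\zeta<\omega_1\rangle$ in $\prod_n\lambda_n$ such that, for all ζ and all α < β,
$$\min\big(E^n_{\alpha\beta}\setminus g_\zeta(n)\big)<g_{\zeta+1}(n)\quad\text{for almost all }n.$$
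Put $g(n)=\sup_\zeta g_\zeta(n)$. This is an ordinal below $\lambda_n$ of cofinality $\omega_1$. For fixed α < β, the finite set of exceptional $n$ is the same for uncountably many ζ. Hence $g(n)\in E^n_{\alpha\beta}$ for almost all $n$.

Let $\mathcal F_n$ be the family of $g(n)$-coherent subsets of $\lambda_n^+$, and put
$$F^n_\beta=S^n_{g(n)}(f_\beta(n))\cup\{f_\beta(n)\}.$$
For all α < β and almost all $n$, we now have
$$F^n_\beta\in\mathcal F_n,\qquad f_\alpha(n)\in F^n_\beta,\qquad F^n_\beta\cap f_\alpha(n)=F^n_\alpha\cap f_\alpha(n).\tag{1}$$
The third assertion follows from the first two.

**Step 2: the tree.** Let $X=\bigcup_n(\{n\}\times\lambda_n^+)$, a set of size μ. For $x\subseteq X$ write $x_n=\{\gamma:(n,\gamma)\in x\}$.

Say that β > 0 is *above* $x\in P_\kappa X$ if $x_n\subseteq f_\beta(n)$ for almost all $n$. All sufficiently large $\beta<\mu^+$ are above $x$. If α and β are both above $x$, then (1) gives $F^n_\alpha\cap x_n=F^n_\beta\cap x_n$ for almost all $n$.

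Let $T_x$ consist of all $t\subseteq x$ such that:

* (i) for every $n$, the set $t_n$ is the trace on $x_n$ of a member of $\mathcal F_n$;
* (ii) for some (equivalently, every) β above $x$, we have $t_n=F^n_\beta\cap x_n$ for almost all $n$.

To see that $T_x\neq\emptyset$, fix β above $x$. Take $t_n=F^n_\beta\cap x_n$ when $F^n_\beta\in\mathcal F_n$, and $t_n=\emptyset$ for the finitely many other $n$. Both conditions are preserved under restriction to subsets of $x$, so $T$ is a $(\kappa,X)$-tree.

By (ii), a member of $T_x$ is specified by finitely many of its coordinates $t_n$. By (i) and Lemma 3.2(1), $|T_x|\le|x|+\aleph_0<\kappa$. So $T$ is thin.

**Step 3: there is no cofinal branch.** Suppose $b$ is one. For $\alpha<\mu^+$, apply (ii) to $x=\{(n,f_\alpha(n)):n<\omega\}$ and β = α + 1. By (1), $f_\alpha(n)\in b_n$ for almost all $n$. Since the scale is cofinal, some $b_n$ is unbounded in $\lambda_n^+$.

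Fix such an $n$, and let γ < γ′ be in $b_n$. Applying (i) to $\{(n,\gamma),(n,\gamma')\}$ gives a member of $\mathcal F_n$ containing both points. Thus $\gamma\in S^n_{g(n)}(\gamma')$. It follows that every proper initial segment of $b_n$ has size less than $\lambda_n$. This is impossible, because $b_n$ has order type $\lambda_n^+$. ∎

*Proof of Theorem A.* Suppose first that $\operatorname{cf}\mu=\omega$. By Proposition 3.3 there is no reversal at μ, so Lemma 3.1 gives $\mathrm{pp}(\mu)=\mu^+$. Together with (P4), it also gives $\operatorname{cf}([\mu]^\chi,\subseteq)=\mu^+$ for some infinite χ < μ. If μ is a strong limit, then
$$2^\mu=\mu^{\aleph_0}\le\mu^+\cdot2^\chi=\mu^+.$$

Now suppose that $\mu=\aleph_\delta$ has uncountable cofinality. Every cardinal ν of cofinality ω with $\max(\kappa,\delta)<\nu<\mu$ satisfies $\nu<\aleph_\nu$, so the first case applies to it. These cardinals form a stationary subset of μ, and (P5) gives $\mathrm{pp}(\mu)=\mu^+$. If μ is a strong limit, then so are club many ν < μ, and Silver's theorem gives $2^\mu=\mu^+$. ∎

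## 4. Stability of covering matrices

Let θ be an infinite regular cardinal. A *θ-matrix of length δ* is a family $D=\langle D(i,\beta):i<\theta,\ \beta<\delta\rangle$ such that:

* $D(i,\beta)$ increases with $i$, and $\bigcup_iD(i,\beta)=\beta$;
* if $\alpha\in D(i,\beta)$, then $D(i,\alpha)\subseteq D(i,\beta)$;
* if β is a limit ordinal, then some $D(i,\beta)$ contains a club of β.

These are the transitive, uniform covering matrices of [9], with arbitrary length allowed. We say that $D$ *covers* a set if that set is contained in an entry of $D$.

Fix a set $x$, and put
$$s_\beta=\{(i,\xi)\in\theta\times x:\xi\in D(i,\beta)\}.$$
Write $s\subseteq^*t$ if $s\setminus t\subseteq i\times x$ for some $i<\theta$. The first two matrix conditions give
$$Y\subseteq D(i,\beta)\ \Longrightarrow\ \bigcup_{\alpha\in Y}s_\alpha\subseteq^*s_\beta.\tag{2}$$
In particular, $s_\alpha\subseteq^*s_\beta$ whenever α ≤ β.

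Call $D$ *stable on $x$* if there is $\alpha^*<\delta$ such that $s_\beta\subseteq^*s_{\alpha^*}$ for all β < δ. It suffices to check this for cofinally many β. If $\alpha^*$ is a witness, so is every larger ordinal below δ.

**Lemma 4.1.** *Let $D$ be a θ-matrix of length δ, and let $\chi=|x|+\theta$. Then $D$ is stable on $x$ in each of the following cases:*

1. *$\operatorname{cf}\delta>\chi^{+3}$;*
2. *$\operatorname{cf}\delta=\kappa>\chi$, and $R(\kappa,\chi)$ holds;*
3. *$\operatorname{cf}\delta>\chi$, and there is a cofinal $H\subseteq\delta$ such that $D$ covers $H\cap\gamma$ for every γ < δ.*

For δ the successor of a singular cardinal of cofinality θ, case 1 is due to Lambie-Hanson and Stejskalová [8]. We prove it by Shelah's club-guessing method. Case 2 adapts the reflection argument of [9].

*Proof.* (1) Suppose $D$ is not stable on $x$. Put $\lambda=\chi^{+3}$, and let $\mathcal C$ be given by (P6). We build an increasing continuous sequence $\langle\alpha_\xi:\xi\le\lambda\rangle$ in δ. Given the sequence through $\alpha_\xi$, put
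$$u_{\xi,C}=\bigcup\{s_{\alpha_\eta}:\eta\in C,\ \eta\le\xi\}\qquad(C\in\mathcal C).$$
Since $\operatorname{cf}\delta>\lambda$, there is $\beta_\xi\in(\alpha_\xi,\delta)$ such that, for every $C\in\mathcal C$, if $u_{\xi,C}\subseteq^*s_\beta$ for some β < δ, then $u_{\xi,C}\subseteq^*s_{\beta_\xi}$. Choose $\alpha_{\xi+1}\in(\beta_\xi,\delta)$ with $s_{\alpha_{\xi+1}}\not\subseteq^*s_{\beta_\xi}$.

Some $D(i,\alpha_\lambda)$ contains a club of $\alpha_\lambda$. It therefore contains $\{\alpha_\eta:\eta\in C\}$ for some $C\in\mathcal C$. By (2), $u_{\xi,C}\subseteq^*s_{\alpha_\lambda}$ for every ξ < λ, and hence $u_{\xi,C}\subseteq^*s_{\beta_\xi}$.

If ξ < ξ′ are in $C$, then
$$s_{\alpha_{\xi+1}}\subseteq^*s_{\alpha_{\xi'}}\subseteq u_{\xi',C},$$
so $u_{\xi',C}\ne u_{\xi,C}$. Thus $\langle u_{\xi,C}:\xi\in C\rangle$ is a strictly increasing $\chi^+$-sequence of subsets of $\theta\times x$. This is impossible, since $|\theta\times x|\le\chi$.

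(2) Let $S$ witness $R(\kappa,\chi)$, and let $\pi:\kappa\to\delta$ be increasing, continuous and cofinal. For $p\in\theta\times x$, put $S_p=\{\xi\in S:p\in s_{\pi(\xi)}\}$. Let $P$ be the set of $p$ for which $S_p$ is stationary.

Choose ε < κ of uncountable cofinality at which all the $S_p$ with $p\in P$ reflect. Some $D(i,\pi(\varepsilon))$ contains a club of $\pi(\varepsilon)$, and therefore meets $\pi[S_p]$ for every $p\in P$. By (2), $P\subseteq^*s_{\pi(\varepsilon)}$.

On the other hand, $s_{\pi(\xi)}\subseteq P$ for every $\xi\in S$ outside the nonstationary set $\bigcup_{p\notin P}S_p$. So $\pi(\varepsilon)$ witnesses stability.

(3) The set $\bigcup_{\alpha\in H}s_\alpha$ has size at most χ, so it equals $\bigcup_{\alpha\in H\cap\gamma}s_\alpha$ for some γ < δ. Choose $i$ and β with $H\cap\gamma\subseteq D(i,\beta)$. By (2), β witnesses stability. ∎

## 5. Proof of Theorem B

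Assume the hypotheses of Theorem B. Write $u(\lambda)=\operatorname{cf}(P_\kappa\lambda,\subseteq)$.

Let $I\subseteq P_\kappa Z$. Call a map $c:I\to I$ *tame* if $y\subseteq c(y)$ for all $y\in I$, and
$$|\{c(y):y\in I,\ y\subseteq x\}|<\kappa\quad\text{for every }x\in P_\kappa Z.$$
We prove the following by induction on cardinals λ ≥ κ.

> $(*_\lambda)$ There is a tame map on $P_\kappa\lambda$. Moreover, $u(\lambda)\le\lambda^+$, and $u(\lambda)\le\lambda$ if $\operatorname{cf}\lambda\ge\kappa$.

At singular cardinals of small cofinality we use the next lemma. It builds a matrix and a tame map together, so that the entries of the matrix are closed under the map.

**Lemma 5.1.** *Let ν > κ be a cardinal of cofinality θ < κ, and assume $(*_\lambda)$ for all cardinals λ with κ ≤ λ < ν. Let $\mathcal A\subseteq[\nu]^{<\nu}$ have size at most $\nu^+$. Then there are a θ-matrix $D$ of length $\nu^+$ and a club $E\subseteq\nu^+$ such that:*

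1. *all entries of $D$ have size less than ν, and $D$ covers every member of $\mathcal A$;*
2. *there is a tame map on $I=\{y\in P_\kappa(\nu^+):D\text{ covers }y\}$;*
3. *the entries $D(i,\beta)$ with $\beta\in E$ have fewer than κ traces on each $x\in P_\kappa(\nu^+)$.*

*Proof.* **Preparation.** List the members of $\mathcal A$ in a sequence $\langle z_\beta:\beta<\nu^+\rangle$ with $z_\beta\subseteq\beta$, padding with empty sets. Under (a) or (b), let $E=\nu^+$. Under (c), also include in the list the sets $a_\alpha$ witnessing weak approachability. In that case let $E$ be a witnessing club, shrunk so that whenever $\alpha<\delta\in E$, the set $a_\alpha$ is listed before stage δ.

The three cases of Lemma 4.1 correspond to (a), (b) and (c). In each case we obtain:

> (†) Suppose $\delta\in E$ has cofinality κ. Then every θ-matrix of length δ that covers each $z_\beta$, for β < δ, is stable on every set of size less than κ.

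Fix an increasing sequence $\langle\nu_i:i<\theta\rangle$ of regular cardinals above κ, cofinal in ν. For every $Z\in[\nu^+]^{<\nu}$, fix a tame map $c_Z$ on $P_\kappa Z$. Such a map exists by hypothesis if $|Z|\ge\kappa$. Otherwise, use the constant map with value $Z$.

We construct the entries $D(i,\beta)$ by recursion on β, ensuring that $|D(i,\beta)|\le\nu_i$ and that some $D(i,\beta)$ contains $z_\beta$.

**The map.** Suppose the matrix has been constructed below $\beta\le\nu^+$. Let $I_\beta$ be the family of $y\in P_\kappa(\nu^+)$ contained in some $D(i,\alpha)$ with $\alpha\in E\cap\beta$. For $y\in I_\beta$, let $r(y)$ be the least such α. Let $i(y)$ be the least $i$ with $y\subseteq D(i,r(y))$. Put
$$c(y)=c_{D(i(y),r(y))}(y).$$
Then $y\subseteq c(y)\subseteq D(i(y),r(y))$, and these values do not change at later stages.

*Claim. The map $c$ is tame on $I_\beta$.*

Fix $x\in P_\kappa(\nu^+)$, and put $R=\{r(y):y\in I_\beta,\ y\subseteq x\}$. Suppose $|R|\ge\kappa$, and let δ be the supremum of the first κ members of $R$. Then δ ≤ β, $\delta\in E$ and $\operatorname{cf}\delta=\kappa$. By (†), the matrix below δ is stable on $x$, and we may take a witness $\alpha^*\in E\cap\delta$.

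Choose $y\in I_\beta$ with $y\subseteq x$ and $\alpha^*<r(y)<\delta$. For all sufficiently large $i$,
$$y\subseteq D(i,r(y))\cap x\subseteq D(i,\alpha^*).$$
This contradicts the minimality of $r(y)$.

So $|R|<\kappa$. Since θ < κ, fewer than κ of the maps $c_Z$ are used on subsets of $x$. Each takes fewer than κ values there. As κ is regular, the claim follows.

**The next entries.** Suppose $\beta<\nu^+$. Choose a ⊆-increasing sequence $\langle N_i:i<\theta\rangle$ with union β and $|N_i|\le\nu_i$. Arrange that some $N_i$ contains $z_\beta$ and, if β is a limit ordinal, a club of β.

Let $D(i,\beta)$ be the least set $N\supseteq N_i$ such that:

* $D(i,\alpha)\subseteq N$ for all $\alpha\in N$;
* $c(y)\subseteq N$ for all $y\in I_\beta$ with $y\subseteq N$.

This closure is a subset of β and is reached in κ steps.

To bound its size, suppose $|N|\le\nu_i$. By $(*_{\nu_i})$, the set $P_\kappa N$ has a cofinal subset of size at most $\nu_i$. By the Claim, $c$ therefore takes at most $\nu_i$ values on subsets of $N$. So each closure step preserves the bound $\nu_i$, and $|D(i,\beta)|\le\nu_i$.

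If $i<j$, then $D(j,\beta)$ contains $N_i$ and satisfies the closure conditions for $i$. Hence $D(i,\beta)\subseteq D(j,\beta)$. The other matrix conditions hold by construction.

**Verification.** Conclusion 1 is immediate. Since $E$ is unbounded, $I=I_{\nu^+}$, so the Claim gives conclusion 2.

Let $\beta\in E$ and $y\in P_\kappa D(i,\beta)$. We check that $c(y)\subseteq D(i,\beta)$. If $y\in I_\beta$, this holds by construction. Otherwise $r(y)=\beta$ and $i(y)\le i$, so $c(y)\subseteq D(i(y),\beta)\subseteq D(i,\beta)$.

Apply this to a trace $y=D(i,\beta)\cap x$, where $x\in P_\kappa(\nu^+)$. We get
$$y\subseteq c(y)\cap x\subseteq D(i,\beta)\cap x=y.$$
So every such trace satisfies $y=c(y)\cap x$. By tameness there are fewer than κ of them, which is conclusion 3. ∎

### The induction

**Case 1: λ = κ.** Let $c(y)$ be the least ordinal that includes $y$ as a subset. This map takes at most $|x|+\aleph_0$ values on subsets of $x$, so it is tame. It also shows that $u(\kappa)\le\kappa$.

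**Case 2: λ > κ and $\operatorname{cf}\lambda\ge\kappa$.** For each γ < λ, fix a tame map $c_\gamma$ on $P_\kappa\gamma$. For $y\in P_\kappa\lambda$, let $\gamma(y)<\lambda$ be the least ordinal that includes $y$, and put $c(y)=c_{\gamma(y)}(y)$. On subsets of a fixed $x\in P_\kappa\lambda$, the function $\gamma(\cdot)$ takes fewer than κ values. So $c$ is tame. Also,
$$u(\lambda)\le\sum_{\kappa\le\gamma<\lambda}u(|\gamma|)\le\lambda.$$

In the remaining cases λ = ν has cofinality θ < κ. It suffices to find a matrix as in Lemma 5.1 and a set $Z\subseteq\nu^+$ with
$$|Z|=\nu\qquad\text{and}\qquad P_\kappa Z\subseteq I.\tag{3}$$
Indeed, $y\mapsto c(y)\cap Z$ is then a tame map on $P_\kappa Z$. Moreover, there are only $\nu^+$ entries, and by induction each $P_\kappa D(i,\beta)$ has a cofinal subset of size less than ν. Hence $u(\nu)\le\nu^+$.

**Case 3: θ = ω.** Apply Lemma 5.1 with $\mathcal A=\emptyset$. Put
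$$X=\omega\times\nu^+,\qquad Q_\beta=\{(n,\alpha):\alpha\in D(n,\beta)\}.$$
For $x\in P_\kappa X$, let $T_x$ be the family of sets equal to $Q_\beta\cap x$ for unboundedly many $\beta\in E$. These families are closed under restriction.

Let $x'$ be the projection of $x$ to $\nu^+$. By Lemma 4.1(1) with $\delta=\nu^+$, there is $\alpha^*$ such that every $\beta\ge\alpha^*$ satisfies
$$D(n,\beta)\cap x'=D(n,\alpha^*)\cap x'\quad\text{for almost all }n.$$
For $\beta\in E$, Lemma 5.1(3) leaves fewer than κ possibilities for the finitely many exceptional traces. So $Q_\beta\cap x$ takes fewer than κ values for $\beta\in E\setminus\alpha^*$. It follows that $0<|T_x|<\kappa$.

Thus $T$ is a thin $(\kappa,X)$-tree. By $\mathrm{TP}_\kappa$, it has a cofinal branch $b$.

For every $\alpha<\nu^+$, the branch $b$ agrees on $\omega\times\{\alpha\}$ with some $Q_\beta$, where β > α. Hence $(n,\alpha)\in b$ for some $n$. We can therefore fix $n$ and a set $Z$ of size ν with $\{n\}\times Z\subseteq b$. If $y\in P_\kappa Z$, then $b$ agrees with some $Q_\beta$ on $\{n\}\times y$, so $y\subseteq D(n,\beta)$. This proves (3).

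**Case 4: ω < θ < κ.** We use a pressing-down argument in the style of Silver's theorem. By (P3), fix an increasing continuous sequence $\langle\mu_i:i<\theta\rangle$ of cardinals above κ, cofinal in ν, and a scale $\langle f_\alpha:\alpha<\nu^+\rangle$ in $\prod_i\mu_i^+$.

By induction, there are cofinal families $\{w^i_\xi:\xi<\mu_i^+\}\subseteq P_\kappa\mu_i$. Fix injections $e^i_\alpha:f_\alpha(i)\to\mu_i$. For $\alpha<\nu^+$ and $j<\theta$, put
$$W_{\alpha,j}=\bigcup\{w^i_\xi:i<\theta,\ \xi<f_\alpha(i),\ e^i_\alpha(\xi)<\mu_j\}.$$
This set has size at most $\mu_j$.

Given $y\in P_\kappa\nu$, choose $h(i)<\mu_i^+$ with $y\cap\mu_i\subseteq w^i_{h(i)}$. Choose α such that $h(i)<f_\alpha(i)$ for all large $i$. For every large limit $i$, continuity gives $j<i$ with $e^i_\alpha(h(i))<\mu_j$. By Fodor's lemma, a single $j$ works for unboundedly many $i$. Then $y\subseteq W_{\alpha,j}$.

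Apply Lemma 5.1 with $\mathcal A=\{W_{\alpha,j}:\alpha<\nu^+,\ j<\theta\}$. Then (3) holds with $Z=\nu$. This completes the induction.

### Conclusion of the proof

For regular λ ≥ κ, clearly $u(\lambda)\ge\lambda$, so $u(\lambda)=\lambda$.

Let μ > κ be singular with $\operatorname{cf}\mu<\kappa$. Fix a cofinal $\mathcal W\subseteq P_\kappa\mu$ of size at most $\mu^+$. If $a$ is a set of fewer than κ regular cardinals in $(\kappa,\mu)$, then the functions $\lambda\mapsto\sup(w\cap\lambda)$, for $w\in\mathcal W$, are cofinal in $\prod a$. Hence $\mathrm{pp}(\mu)=\mu^+$. If μ is a strong limit, then also
$$2^\mu=\mu^{\operatorname{cf}\mu}\le u(\mu)\cdot2^{<\kappa}\le\mu^+.$$

For singular μ > κ with $\operatorname{cf}\mu\ge\kappa$, the same conclusions follow from the case of countable cofinality, by (P5) and Silver's theorem. This proves Theorem B. ∎
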